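\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmone}{Theorem 1}
\newtheorem*{thmtwo}{Theorem 2}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[A short derivation of the defocusing cubic NLS on $\T^3$]{A short derivation of the defocusing cubic nonlinear Schr\"odinger equation on $\T^3$ from many-body quantum dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gross-Pitaevskii hierarchy, nonlinear Schr\"odinger equation, Liouville equation, Quantum de Finetti Theorem, propagation of chaos}

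\begin{abstract}
Sohinger proved that the Gross-Pitaevskii hierarchy on $\T^3$ is unconditionally unique at the regularity of the energy, and used this to derive the defocusing cubic nonlinear Schr\"odinger equation from the dynamics of $N$ bosons. We give a short proof of both results. Apart from textbook analysis, it uses only the Weak Quantum de Finetti Theorem. Uniqueness follows by testing the de Finetti measures against observables transported by a finite-dimensional flow, which is controlled by one linear estimate coming from a Weyl sum. The many-body limit is taken without higher-order energy estimates. The argument extends the range of the scaling exponent of the interaction from $0<\beta<\frac35$ to $0<\beta<1$, and it gives convergence of the whole sequence, uniformly on bounded time intervals.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup of the problem}

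Let $\Lambda=\T^3=(\R/2\pi\Z)^3$ and $\lambda\in\{1,-1\}$. The \emph{Gross-Pitaevskii (GP) hierarchy} is the system
\begin{equation}\label{GP}
i\partial_t\gamma^{(k)}=\sum_{j=1}^k[-\Delta_{x_j},\gamma^{(k)}]+\lambda\sum_{j=1}^kB_{j,k+1}\gamma^{(k+1)},\qquad k\geq1,
\end{equation}
for operators $\gamma^{(k)}(t)$ on $L^2(\Lambda^k)$. The collision operator is $B_{j,k+1}\gamma=\Tr_{k+1}[\delta(x_j-x_{k+1}),\gamma]$. The tensor powers $|u\ra\la u|^{\otimes k}$ satisfy \eqref{GP} whenever $u$ satisfies the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\lambda|u|^2u .
\end{equation}
We write $S_t\phi$ for the solution of \eqref{NLS} which is continuous in $H^1(\Lambda)$ and equals $\phi$ at $t=0$. It is global in the defocusing case $\lambda=1$ \cite{B}. The facts about $S_t$ that we use are proved below.

On the many-body side, fix a smooth, even, compactly supported $V\geq0$ on $\R^3$ with $\int V=1$. (Evenness makes the Hamiltonian symmetric in the particles.) Let $V_N$ be the periodization of $N^{3\beta}V(N^\beta x)$, and let
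\[
H_N=-\sum_{j=1}^N\Delta_{x_j}+\frac1N\sum_{\ell<j}V_N(x_\ell-x_j)
\]
act on the space $L^2_{sym}(\Lambda^N)$ of symmetric functions. Given $\Psi_N$ in this space, put
\[
\Psi_{N,t}=e^{-itH_N}\Psi_N,\qquad \gamma^{(k)}_{N,t}=\Tr_{k+1,\dots,N}|\Psi_{N,t}\ra\la\Psi_{N,t}| .
\]

Spohn's strategy \cite{Sp1} for deriving \eqref{NLS} has three steps: the marginals $\gamma^{(k)}_{N,t}$ are compact, their limits solve \eqref{GP}, and solutions of \eqref{GP} are unique. On $\T^3$, the first two steps are due to Elgart, Erd\H{o}s, Schlein, and Yau \cite{EESY}, for $\beta<\frac35$. Sohinger \cite{So} supplied the third and completed the derivation. We give a new proof of his two theorems.

\begin{thmone}[Unconditional uniqueness]
Let $\lambda=\pm1$. Consider mild solutions of \eqref{GP} in $L^\infty_{t\in[0,T]}\mathfrak H^1$ which, at each time, are weak-$*$ limits of marginals of bosonic states. Two such solutions with the same initial data coincide.
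\end{thmone}

The definitions, together with a formula for the solution, are given in Subsection \ref{sub:unique}.

\begin{thmtwo}[Derivation of the defocusing cubic NLS]
Let $\lambda=1$ and $0<\beta<1$, and let $\phi\in H^1(\Lambda)$ have $\|\phi\|_{L^2}=1$. Assume that $\Psi_N\in L^2_{sym}(\Lambda^N)$ satisfies
\begin{itemize}
\item[1)] $\sup_N\frac1N\la\Psi_N,H_N\Psi_N\ra<\infty$,
\item[2)] $\Tr\big|\gamma^{(1)}_{N,0}-|\phi\ra\la\phi|\big|\to0$ as $N\to\infty$.
\end{itemize}
Then, for every $k\geq1$ and $T>0$,
\begin{equation}\label{conv}
\lim_{N\to\infty}\ \sup_{t\in[0,T]}\Tr\Big|\gamma^{(k)}_{N,t}-|S_t\phi\ra\la S_t\phi|^{\otimes k}\Big|=0 .
\end{equation}
\end{thmtwo}

In \cite{So}, this is stated for $\beta<\frac35$ and along a subsequence. The product states $\Psi_N=\phi^{\otimes N}$ are admissible, because $\la|\phi|^2,V_N*|\phi|^2\ra\leq\|\phi\|_{L^4}^4$.

\subsection{Physical interpretation}

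Assumption 2) describes a Bose-Einstein condensate: almost all of the particles are in the state $\phi$. Theorem 2 says that condensation persists and that the condensate moves according to \eqref{NLS}. The energy per particle is only required to be bounded, and it may exceed the NLS energy of $\phi$.

\subsection{Additional related results}

The derivation on $\R^3$ is due to Erd\H{o}s, Schlein, and Yau \cite{ESY}, who proved uniqueness by a Feynman graph expansion. Klainerman and Machedon \cite{KM} recast the combinatorics as a boardgame. T.~Chen, Hainzl, Pavlovi\'c, and Seiringer \cite{CHPS} combined the boardgame with the Quantum de Finetti Theorem and a tree expansion. The proof in \cite{So} carries this scheme to $\T^3$ by means of the trilinear estimates of Herr, Tataru, and Tzvetkov \cite{HTT}.

A second route passes through the Liouville equation for the de Finetti measures, as in the work of Ammari and Nier \cite{AN2}. Ammari, Liard, and Rouffort \cite{ALR} showed that a hierarchy is equivalent to such an equation. By a superposition principle in infinite dimensions, they reduced its uniqueness to the uniqueness of weak solutions of the underlying PDE. The latter is a separate theorem, available for \eqref{NLS} from \cite{HS,Ki}. This route is also the one taken in the recent work of X.~Chen, Holmer, and Shen \cite{CHS} on the quintic hierarchy.

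We use the Liouville equation of \cite{ALR}, but neither of these two further theorems. We also use no Duhamel expansion, multilinear estimate or Littlewood-Paley theory, and no result of \cite{EESY} or \cite{So}.

\subsection{Main ideas of the proof}

To identify the de Finetti measure at time $t$, we transport an observable backwards from time $t$. This idea comes from Spohn's treatment of the Vlasov hierarchy \cite{Sp2}, and it appears in \cite[Section 3]{CHPS} for strong solutions of \eqref{GP} on $\R^d$. We transport along the frequency-truncated flow, so that the observable is a smooth function of finitely many variables. The truncation error tends to zero in $L^2$ since $H^1\subset L^6$. It is therefore enough to bound the derivative of the truncated flow on $L^2$. For a single solution of the NLS, this comparison with the truncated flow is used by Luo and Zheng \cite[Section 2]{LZ}, and a related argument with the exact flow is in \cite[Section 2]{CHS}. Here we apply it directly to measures.

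The bound on the derivative follows from a linear $L^{8/3}_tL^\infty_x$ estimate. The use of Weyl sums for periodic Strichartz estimates goes back to Bourgain \cite{B}, and we run the local theory in $L^p_tL^\infty_x$ as Burq, G\'erard, and Tzvetkov do \cite{BGT}.

For Theorem 2, we cut off the energy as in \cite{ESY}. The higher-order energy estimates of \cite{EESY,ESY} serve two purposes, and we replace them in both. The $H^1$ bound on the limit comes from the fact that one-body averages asymptotically commute with $H_N/N$. The passage from $V_N$ to $\delta$ comes from an $H^{-1}$ bound on the field felt by one particle. This bound is a Fourier version of Pickl's smearing of the potential \cite{P}.

\subsection{Organization of the paper}

Section \ref{sec:notation} fixes the notation. Section \ref{sec:linear} contains the linear estimate and the bounds on the truncated flow. Theorem 1 is proved in Section \ref{sec:unique}, and Theorem 2 in Section \ref{sec:derivation}.

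\section{Notation and known facts}\label{sec:notation}

\subsection{Function spaces}

Inner products are antilinear in the first argument, and $\|\cdot\|$ is the $L^2$ norm or the operator norm. For $n\in\Z^3$, let $e_n=(2\pi)^{-3/2}e^{in\cdot x}$ and $\la n\ra=(1+|n|^2)^{1/2}$. We write $P_L$ for the orthogonal projection onto $\cH_L=\operatorname{span}\{e_n:|n|\leq L\}$, where $L\geq1$. We set $\|\psi\|_{H^1}^2=\la\psi,(1-\Delta)\psi\ra$ and
\[
\cB_M=\{\psi:\|\psi\|_{H^1}\leq M\}.
\]
This ball always carries the topology of $L^2$, in which it is compact.

A \emph{polynomial} is a polynomial in finitely many of the numbers $\la e_n,\psi\ra$ and their conjugates. By the Stone-Weierstrass theorem, polynomials are dense in $C(\cB_M)$.

Let $F(\psi)=|\psi|^2\psi$. The Leibniz rule, H\"older's inequality and $H^1\subset L^6$ give
\begin{align}
\|F(\psi)\|_{H^1}&\lesssim\|\psi\|_{L^\infty}^2\|\psi\|_{H^1},\label{F1}\\
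\|F(\psi)-F(\psi')\|&\lesssim M^2\|\psi-\psi'\|_{H^1}\qquad(\psi,\psi'\in\cB_M).\label{F2}
\end{align}
On $\cB_M$, convergence in $L^2$ implies convergence in $L^3$, so $F:\cB_M\to L^1$ is continuous.

The vector field of \eqref{NLS} is $X(\psi)=i\Delta\psi-i\lambda F(\psi)$. If a $C^1$ function $G$ depends only on $P_L\psi$, then $DG[X]$ denotes the function $\psi\mapsto DG(P_L\psi)[P_LX(\psi)]$, where $D$ is the real derivative. This function is continuous on $\cB_M$.

\subsection{Density matrices}

A \emph{bosonic state} is a non-negative operator of trace one on $L^2_{sym}(\Lambda^N)$. For $m,n\in(\Z^3)^k$, put $e_m=e_{m_1}\otimes\dots\otimes e_{m_k}$ and
\[
J=J_{m,n}=|e_m\ra\la e_n|,\qquad p_J(\psi)=\la\psi^{\otimes k},J\psi^{\otimes k}\ra,\qquad \omega_J=|m|^2-|n|^2 .
\]
The $p_J$ are the monomials having equal degrees in $\psi$ and $\overline\psi$. By the chain rule,
\begin{equation}\label{DpX}
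Dp_J[X](\psi)=i\omega_Jp_J(\psi)+i\lambda\sum_{\ell=1}^k\big\la\psi^{\otimes k},\big[|\psi(x_\ell)|^2,J\big]\psi^{\otimes k}\big\ra .
\end{equation}
The collision operator acts on kernels by restriction:
\[
(B_{j,k+1}\gamma)(\vec x;\vec x\,')=\gamma(\vec x,x_j;\vec x\,',x_j)-\gamma(\vec x,x_j';\vec x\,',x_j').
\]
Thus, for a probability measure $\mu$ on $\cB_M$,
\begin{equation}\label{collision}
B_{j,k+1}\int|\psi\ra\la\psi|^{\otimes(k+1)}d\mu=\int\Big[|\psi(x_j)|^2,|\psi\ra\la\psi|^{\otimes k}\Big]d\mu .
\end{equation}

\section{A linear estimate and the truncated flow}\label{sec:linear}

\begin{lemma}\label{lem:linear}
For trigonometric polynomials $f$ on $\Lambda$, we have $\|e^{it\Delta}f\|_{L^{8/3}([0,1],L^\infty)}\lesssim\|f\|_{H^1}$.
\end{lemma}

\begin{proof}
For $r>0$, let $\theta_r(t,y)=\sum_{a\in\Z}e^{-(r+it)a^2+iay}$. Expanding $|\theta_r|^2$ with summation indices $b+q$ and $b$ gives
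\[
|\theta_r(t,y)|^2=\sum_{q\in\Z}e^{iqy-rq^2/2}\sum_{b\in\Z}g_q(b+\tfrac q2),\qquad g_q(\xi)=e^{-2r\xi^2-2itq\xi}.
\]
The Fourier transform of $g_q$ is a positive Gaussian. By Poisson summation, the inner sum is therefore at most $\sum_bg_q(b)$ in absolute value. Hence
\[
\sup_y|\theta_r(t,y)|^2\leq\Theta_r(t):=\sum_{q,b\in\Z}e^{-r(q^2/2+2b^2)}e^{-2iqbt}=\sum_{n\in\Z}c_ne^{-2int}.
\]
Here $c_0\lesssim1+r^{-1/2}$. For $n\neq0$, the inequality $q^2/2+2b^2\geq2|qb|$ and the divisor bound $d(n)\lesssim n^{1/8}$ give $0\leq c_n\lesssim|n|^{1/8}e^{-2r|n|}$. By Parseval's identity, $\int_{-\pi}^\pi\Theta_r^2\,dt\lesssim1+r^{-5/4}$. It follows that $\kappa(t):=\int_0^\infty e^{-r}\Theta_r(t)^{3/2}dr$ satisfies
\[
\|\kappa\|_{L^{4/3}([-1,1])}\lesssim\int_0^\infty e^{-r}(1+r^{-15/16})\,dr<\infty .
\]

The convolution kernel of $e^{(r+it)\Delta}$ is $(2\pi)^{-3}\prod_{j=1}^3\theta_r(t,x_j)$, which is bounded by $\Theta_r(t)^{3/2}$. Given $g\in C([0,1]\times\Lambda)$, put $w=\int_0^1e^{-it\Delta}g(t)\,dt$. Then
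\[
\|w\|_{H^{-1}}^2=\int_0^\infty e^{-r}\la w,e^{r\Delta}w\ra\,dr\leq\int_0^1\!\!\int_0^1\kappa(t-s)\|g(t)\|_{L^1}\|g(s)\|_{L^1}\,ds\,dt\lesssim\|g\|^2_{L^{8/5}_tL^1_x},
\]
by Young's inequality with $\frac34+\frac58+\frac58=2$. Since $\int_0^1\la g(t),e^{it\Delta}f\ra\,dt=\la w,f\ra$, the lemma follows by duality.
\end{proof}

Let $S^L_t$ be the flow on $\cH_L$ of the ordinary differential equation
\[
\dot v=X_L(v):=i\Delta v-i\lambda P_LF(v).
\]
It preserves $\|v\|$, so it is global and smooth.

\begin{lemma}\label{lem:flow}
For every $M>0$ there are $\tau,C>0$, independent of $L$, with the following properties.
\begin{itemize}
\item[i)] If $z\in\cH_L\cap\cB_M$ and $t\in[0,\tau]$, then $\|S^L_tz\|_{H^1}\leq C$ and $\|DS^L_t(z)\|_{L^2\to L^2}\leq C$.
\item[ii)] As $L\to\infty$, $S_t^LP_L\psi$ converges in $L^2$, uniformly in $t\in[0,\tau]$ and $\psi\in\cB_M$. The limit $S_t\psi$ is a solution of \eqref{NLS} in $C([0,\tau],H^1)$ with initial value $\psi$.
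\end{itemize}
\end{lemma}

\begin{proof}
Let $v(t)=S^L_tz$ and $Y(t)=\|v\|_{L^\infty([0,t],H^1)}+\|v\|_{L^{8/3}([0,t],L^\infty)}$, where $t\leq1$. Duhamel's formula, Lemma \ref{lem:linear}, Minkowski's inequality and \eqref{F1} give
\[
Y(t)\lesssim M+\int_0^t\|v\|_{L^\infty}^2\|v\|_{H^1}\,ds\leq M+t^{1/4}Y(t)^3 .
\]
Since $Y$ is continuous and $Y(0)\leq M$, we get $Y(\tau)\lesssim M$ for some $\tau=\tau(M)>0$. In particular,
\begin{equation}\label{L2Linf}
\int_0^\tau\|v\|_{L^\infty}^2\,dt+\int_0^\tau\|F(v)\|_{H^1}\,dt\lesssim_M1 .
\end{equation}
The linearized equation is $\dot w=i\Delta w-i\lambda P_L(2|v|^2w+v^2\overline w)$. Its solutions satisfy $\frac d{dt}\|w\|\leq3\|v\|_{L^\infty}^2\|w\|$, so i) follows from Gronwall's inequality.

For ii), take $L<L'$, and let $v=S^L_tP_L\psi$ and $v'=S^{L'}_tP_{L'}\psi$. Then $\|v(0)-v'(0)\|\leq M/L$. Writing $P_LF(v)-P_{L'}F(v')=P_{L'}(F(v)-F(v'))-(P_{L'}-P_L)F(v)$, we find
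\[
\frac d{dt}\|v-v'\|\lesssim\big(\|v\|_{L^\infty}^2+\|v'\|_{L^\infty}^2\big)\|v-v'\|+L^{-1}\|F(v)\|_{H^1}.
\]
By \eqref{L2Linf} and Gronwall's inequality, $\|v-v'\|\lesssim_M1/L$ on $[0,\tau]$. The limit $u$ inherits the bound on $Y(\tau)$ by Fatou's lemma. It satisfies Duhamel's formula for \eqref{NLS}, as one sees on each Fourier coefficient. By \eqref{F1}, $F(u)\in L^1([0,\tau],H^1)$, and so $u\in C([0,\tau],H^1)$.
\end{proof}

\section{An unconditional uniqueness result}\label{sec:unique}

\subsection{The Weak Quantum de Finetti Theorem}

The following is the one result that we quote.

\begin{theorem}[\cite{AN1}, {\cite[Theorem 2.2]{LNR}}]\label{deFinetti}
Let $\Gamma_N$ be bosonic states on $L^2_{sym}(\Lambda^N)$. Assume that, for each $k$, $\Tr_{k+1,\dots,N}\Gamma_N$ converges to $\gamma^{(k)}$ in the weak-$*$ topology of the trace class. Then there is a unique Borel probability measure $\mu$ on the closed unit ball of $L^2(\Lambda)$ which is invariant under $\psi\mapsto e^{i\vartheta}\psi$ and satisfies
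\[
\gamma^{(k)}=\int|\psi\ra\la\psi|^{\otimes k}\,d\mu(\psi)\qquad\text{for all }k\geq1 .
\]
\end{theorem}

We call $\mu$ the \emph{de Finetti measure} of $(\gamma^{(k)})_k$. The theorem also applies along subsequences, since a missing $\Gamma_N$ can be defined as a marginal of the next available one. We will twice use the following consequence of monotone convergence and Chebyshev's inequality:
\begin{equation}\label{support}
\text{if }\int\|P_L\psi\|_{H^1}^{2k}\,d\mu\leq M^{2k}\text{ for all $k$ and $L$, then }\mu(\cB_M)=1 .
\end{equation}

\subsection{The Liouville equation}

\begin{definition}
A family $(\mu_t)_{t\in[0,T]}$ of Borel probability measures on $\cB_M$ \emph{solves the Liouville equation} if, for all polynomials $p$ and all $t\in[0,T]$,
\begin{equation}\label{Liouville}
\int p\,d\mu_t-\int p\,d\mu_0=\int_0^t\!\!\int Dp[X]\,d\mu_s\,ds .
\end{equation}
\end{definition}

If every $\mu_t$ is invariant under $\psi\mapsto e^{i\vartheta}\psi$, it is enough to check \eqref{Liouville} for $p=p_J$. Indeed, for any other non-constant monomial, both $p$ and $Dp[X]$ are multiplied by a non-trivial character under this action, and both sides of \eqref{Liouville} vanish.

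\begin{proposition}\label{prop:Liouville}
Let $(\mu_t)_{t\in[0,T]}$ solve the Liouville equation on $\cB_M$. Then, for $\mu_0$-almost every $\psi$, the solution $S_t\psi$ exists on $[0,T]$. Moreover, $\mu_t$ is the image of $\mu_0$ under $S_t$.
\end{proposition}

\begin{proof}
By \eqref{Liouville}, $t\mapsto\int p\,d\mu_t$ is continuous for polynomials $p$, hence for all $p\in C(\cB_M)$. So the inner integral in \eqref{Liouville} is continuous in $s$, and the product rule gives
\begin{equation}\label{Liouville2}
\int G(t,P_L\psi)\,d\mu_t-\int G(0,P_L\psi)\,d\mu_0=\int_0^t\!\!\int\big(\partial_sG+DG[X]\big)\,d\mu_s\,ds
\end{equation}
whenever $G(s,z)$ is a polynomial on $\R\times\cH_L$. By the Weierstrass theorem in $C^1$, \eqref{Liouville2} holds for every smooth $G$ on $\R\times\cH_L$.

Let $\tau$ be as in Lemma \ref{lem:flow} and let $t\leq\min(\tau,T)$. Fix a polynomial $p$, and take $L$ so large that $p(\psi)=p(P_L\psi)$. We choose
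\[
G(s,z)=p\big(S^L_{t-s}z\big).
\]
This function is constant along the truncated flow, that is, $\partial_sG+DG[X_L]=0$. The integrand on the right of \eqref{Liouville2} therefore equals
\[
DG(s,P_L\psi)\big[P_LX(\psi)-X_L(P_L\psi)\big]=DG(s,P_L\psi)\big[-i\lambda P_L\big(F(\psi)-F(P_L\psi)\big)\big].
\]
The derivative of $p$ is bounded on bounded subsets of $L^2$. By Lemma \ref{lem:flow} i) and \eqref{F2}, the last expression is at most $C_{p,M}\|\psi-P_L\psi\|_{H^1}$ in absolute value. This is bounded on $\cB_M$ and tends to zero pointwise. Dominated convergence and Lemma \ref{lem:flow} ii) now yield
\[
\int p\,d\mu_t=\lim_{L\to\infty}\int p(S_t^LP_L\psi)\,d\mu_0=\int p(S_t\psi)\,d\mu_0 .
\]
Since $S_t:\cB_M\to\cB_C$ is continuous and $p$ is arbitrary, $\mu_t$ is the image of $\mu_0$ under $S_t$.

If $T>\tau$, then $\mu_\tau(\cB_M)=1$ shows that $S_\tau\psi\in\cB_M$ for $\mu_0$-almost every $\psi$. We can thus restart at time $\tau$ with the same $M$, and finitely many steps reach $T$.
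\end{proof}

If $u\in C([0,T],H^1)$ is any solution of \eqref{NLS}, then the Dirac masses $\delta_{u(t)}$ solve the Liouville equation. The proposition thus shows that $u$ is the solution obtained by iterating Lemma \ref{lem:flow}. In particular, the notation $S_t$ is unambiguous.

\subsection{Uniqueness for the hierarchy}\label{sub:unique}

\begin{definition}
A sequence $(\gamma^{(k)}(t))_k$ is a \emph{mild solution of \eqref{GP} in $L^\infty_{t\in[0,T]}\mathfrak H^1$} if there is $M>0$ such that, for all $k\geq1$ and $t\in[0,T]$,
\begin{gather}
\Tr\big|\la\nabla\ra^{\otimes k}\gamma^{(k)}(t)\la\nabla\ra^{\otimes k}\big|\leq M^{2k},\label{H1bound}\\
\gamma^{(k)}(t)=\mathcal U^{(k)}(t)\gamma^{(k)}(0)-i\lambda\sum_{j=1}^k\int_0^t\mathcal U^{(k)}(t-s)B_{j,k+1}\gamma^{(k+1)}(s)\,ds .\label{mild}
\end{gather}
Here $\la\nabla\ra=(1-\Delta)^{1/2}$ and $\mathcal U^{(k)}(t)\gamma=e^{it\sum_j\Delta_{x_j}}\gamma\,e^{-it\sum_j\Delta_{x_j}}$.
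\end{definition}

The precise form of Theorem 1 is as follows.

\begin{theorem}\label{thm:unique}
Let $\lambda=\pm1$, and let $(\gamma^{(k)}(t))_k$ be a mild solution of \eqref{GP} in $L^\infty_{t\in[0,T]}\mathfrak H^1$ which, for each $t$, is a limit as in Theorem \ref{deFinetti}. Let $\mu_0$ be the de Finetti measure of the initial data. Then $S_t\psi$ exists on $[0,T]$ for $\mu_0$-almost every $\psi$, and
\[
\gamma^{(k)}(t)=\int|S_t\psi\ra\la S_t\psi|^{\otimes k}\,d\mu_0(\psi)\qquad\text{for all }k\geq1,\ t\in[0,T].
\]
In particular, the initial data determine the solution.
\end{theorem}

\begin{proof}
Let $\mu_t$ be the de Finetti measure at time $t$. By \eqref{H1bound} and \eqref{support}, it is carried by $\cB_M$. Put $c(t)=\Tr J\gamma^{(k)}(t)=\int p_J\,d\mu_t$. We multiply \eqref{mild} by $J$ and take the trace. By \eqref{collision} and \eqref{DpX},
\[
c(t)=e^{i\omega_Jt}c(0)+\int_0^te^{i\omega_J(t-s)}\int\big(Dp_J[X]-i\omega_Jp_J\big)\,d\mu_s\,ds .
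\]
This is the Duhamel form of \eqref{Liouville} for $p=p_J$. Hence $(\mu_t)$ solves the Liouville equation, and Proposition \ref{prop:Liouville} applies.
\end{proof}

\section{The derivation of the defocusing cubic NLS on $\T^3$}\label{sec:derivation}

From now on, $\lambda=1$ and $0<\beta<1$. Let $h_N=1+H_N/N$ and $V_{\ell j}=V_N(x_\ell-x_j)$. For symmetric $\Psi$ and $N\geq2$,
\begin{equation}\label{energy}
\|\Psi\|_*^2:=\la\Psi,h_N\Psi\ra\geq\la\Psi,(1-\Delta_{x_1})\Psi\ra+\tfrac14\la\Psi,V_{12}\Psi\ra .
\end{equation}
We let $J=J_{m,n}$ act on the first $k$ variables, with $N\geq k+2$. Then
\begin{equation}\label{commutator}
[H_N,J]=\omega_JJ+\frac1N\sum_{\ell\leq k}\ \sum_{j>\ell}[V_{\ell j},J].
\end{equation}
For $\ell\leq k$, the function $|J\Psi|$ does not depend on $x_\ell$. Since $V_N\geq0$ has integral one, it follows that $\|V_{\ell j}^{1/2}J\Psi\|\leq\|\Psi\|$, and the same holds for $J^*=J_{n,m}$. Also $\|V_{\ell j}^{1/2}\Psi\|\leq2\|\Psi\|_*$ by \eqref{energy}. By the Cauchy-Schwarz inequality and \eqref{commutator}, we obtain, for symmetric $\Psi,\Psi'\in H^2(\Lambda^N)$ and uniformly in $N$,
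\begin{equation}\label{commbound}
|\la\Psi',[V_{\ell j},J]\Psi\ra|\lesssim\|\Psi'\|_*\|\Psi\|_*,\qquad|\la\Psi',[H_N,J]\Psi\ra|\lesssim_J\|\Psi'\|_*\|\Psi\|_* .
\end{equation}

\subsection{Approximation of the initial data}

For a bounded operator $a$ on $L^2(\Lambda)$, let $\overline a=\frac1N\sum_{j=1}^Na_j$, where $a_j$ acts on $x_j$. We regard $\overline a$ and $R_N:=h_N^{-1}$ as operators on $L^2_{sym}(\Lambda^N)$. Note that $\|\overline a\|\leq\|a\|$ and $0\leq R_N\leq1$.

\begin{lemma}\label{lem:commute}
If $a$ is compact and $f\in C([0,1])$, then $\|[f(R_N),\overline a]\|\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
By norm approximation, we may take $a=|e_m\ra\la e_n|$ and $f$ a polynomial. By the Leibniz rule, we may then take $f(x)=x$. For symmetric $\Psi$ and $\Psi'$,
\[
\la\Psi',[R_N,\overline a]\Psi\ra=\la R_N\Psi',[\overline a,h_N]R_N\Psi\ra=\frac1N\la R_N\Psi',[a_1,H_N]R_N\Psi\ra .
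\]
Since $\|R_N\Psi\|_*\leq\|\Psi\|$, \eqref{commbound} with $k=1$ gives $\|[R_N,\overline a]\|\lesssim_a1/N$.
\end{proof}

We say that $\Psi$ has \emph{energy at most $K$} if it lies in the spectral subspace $\{h_N\leq K\}$. This property is preserved by $e^{-itH_N}$.

\begin{lemma}\label{lem:cutoff}
Let $\Psi_N$ be unit vectors satisfying the assumptions of Theorem 2. For every large $K$, there are symmetric unit vectors $\Psi_N^K$ of energy at most $K$ such that $\sup_N\|\Psi^K_N-\Psi_N\|\lesssim K^{-1/2}$ and $\la\Psi_N^K,\overline a\,\Psi_N^K\ra\to1$, where $a=|\phi\ra\la\phi|$.
\end{lemma}

\begin{proof}
Choose a continuous $\chi:[1,\infty)\to[0,1]$ which equals $1$ on $[1,K/2]$ and $0$ on $[K,\infty)$. By assumption 1),
\[
\|\Psi_N-\chi(h_N)\Psi_N\|^2\leq2K^{-1}\|\Psi_N\|_*^2\lesssim K^{-1}.
\]
We let $\Psi_N^K$ be the normalization of $\chi(h_N)\Psi_N$. Assumption 2) and $0\leq\overline a\leq1$ imply that $\|(1-\overline a)\Psi_N\|\to0$. Since $\chi(h_N)$ is a continuous function of $R_N$, Lemma \ref{lem:commute} gives $\|(1-\overline a)\Psi^K_N\|\to0$.
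\end{proof}

\subsection{Comparison of the interaction with a smooth one}

For $\ell\leq k$ and a smooth real function $w(x)=(2\pi)^{-3}\sum_{\xi\in\Z^3}w_\xi e^{i\xi\cdot x}$, let
\[
W_\ell[w]=\frac1N\sum_{j>k}w(x_\ell-x_j).
\]

\begin{lemma}\label{lem:contact}
Let $c_\xi=\la\xi\ra^{-2}|w_\xi|^2$. For symmetric $\Psi\in H^1(\Lambda^N)$,
\[
\big|\la\Psi,[W_\ell[w],J]\Psi\ra\big|^2\lesssim_J\|\Psi\|_*^4\Big(\frac1N\sum_\xi c_\xi+\Big(\sum_\xi c_\xi^2\Big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
It suffices to bound $\la\Psi,W_\ell[w]J\Psi\ra$, as the other term is the conjugate of the same expression with $J^*$ in place of $J$. Write $J\Psi=e_m\otimes\Phi$. The function $\Phi(x_{k+1},\dots,x_N)$ is symmetric, and $\|\la\nabla_{x_{k+1}}\ra\Phi\|\leq\|\Psi\|_*$. With $\rho_\xi=\frac1N\sum_{j>k}e^{-i\xi\cdot x_j}$, we have
\[
W_\ell[w]J\Psi=(2\pi)^{-3}\sum_\xi w_\xi\,\big(e^{i\xi\cdot x_\ell}e_m\big)\otimes\rho_\xi\Phi .
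\]
The summands have distinct frequencies $m_\ell+\xi$ in $x_\ell$, and $\la m_\ell+\xi\ra\gtrsim_J\la\xi\ra$. Pairing $H^1$ with $H^{-1}$ in the variable $x_\ell$, we get
\[
|\la\Psi,W_\ell[w]J\Psi\ra|^2\lesssim_J\|\Psi\|_*^2\sum_\xi c_\xi\|\rho_\xi\Phi\|^2 .
\]
We expand $|\rho_\xi|^2$ into diagonal and off-diagonal terms and use the symmetry of $\Phi$. With $U(x)=\sum_\xi c_\xi e^{i\xi\cdot x}$, this gives
\[
\sum_\xi c_\xi\|\rho_\xi\Phi\|^2\leq\frac1N\sum_\xi c_\xi\|\Phi\|^2+\big|\la\Phi,U(x_{k+1}-x_{k+2})\Phi\ra\big| .
\]
By H\"older's inequality and $H^1\subset L^4$ in the variable $x_{k+1}$, the last term is $\lesssim\|U\|\,\|\Psi\|_*^2$. Finally, $\|U\|^2=(2\pi)^3\sum_\xi c_\xi^2$.
\end{proof}

We apply this to $w=V_N-D_L$, where $D_L(x)=(2\pi)^{-3}\sum_{|\xi|\leq L}e^{i\xi\cdot x}$ is the kernel of $P_L$. Then $w_\xi=\widehat V(N^{-\beta}\xi)-\mathbf 1_{|\xi|\leq L}$, where $\widehat V(0)=1$ and $|\widehat V(\xi)|\lesssim\la\xi\ra^{-1}$. Therefore
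\[
\sum_\xi c_\xi\lesssim N^\beta+L,\qquad\lim_{N\to\infty}\sum_\xi c_\xi^2=\sum_{|\xi|>L}\la\xi\ra^{-4}\lesssim\frac1L ,
\]
the limit being by dominated convergence. Since $\beta<1$, we conclude that
\begin{equation}\label{contact}
\limsup_{N\to\infty}\ \sup_{\|\Psi\|_*^2\leq K}\big|\la\Psi,[W_\ell[V_N-D_L],J]\Psi\ra\big|\lesssim_JKL^{-1/4}.
\end{equation}
This is the only place where the size of $\beta$ matters.

\subsection{Proof of Theorem 2}

Assumption 2) implies that $\|\Psi_N\|\to1$, so we may normalize $\Psi_N$. For unit vectors $\Psi$ and $\Psi'$, the marginals of $e^{-itH_N}\Psi$ and $e^{-itH_N}\Psi'$ differ by at most $2\|\Psi-\Psi'\|$ in trace norm. By Lemma \ref{lem:cutoff}, it is therefore enough to prove \eqref{conv} with $\Psi_N^K$ in place of $\Psi_N$, for each large $K$. We fix $K$ and drop it from the notation. Thus $\Psi_{N,t}$ has energy at most $K$ for all $t$, and $\la\phi,\gamma^{(1)}_{N,0}\phi\ra\to1$.

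\medskip
\noindent\textbf{Step 1: Compactness.} Let $P=P_L^{\otimes k}$. By \eqref{energy},
\[
\Tr\big|\gamma^{(k)}_{N,t}-P\gamma^{(k)}_{N,t}P\big|\leq2\big(\Tr(1-P)\gamma^{(k)}_{N,t}\big)^{1/2}\leq2\sqrt{kK}/L .
\]
The entries of the finite matrix $P\gamma^{(k)}_{N,t}P$ are the numbers $\Tr J\gamma^{(k)}_{N,t}$, and
\begin{equation}\label{Heisenberg}
\Tr J\gamma^{(k)}_{N,t}-\Tr J\gamma^{(k)}_{N,0}=i\int_0^t\la\Psi_{N,s},[H_N,J]\Psi_{N,s}\ra\,ds .
\end{equation}
By \eqref{commbound}, these entries are Lipschitz in $t$, uniformly in $N$. We apply the Arzel\`a-Ascoli theorem and a diagonal argument. Every subsequence then has a further subsequence along which, for all $k$, $\gamma^{(k)}_{N,t}$ converges in trace norm, uniformly on $[0,T]$. We work along it, call the limit $\gamma^{(k)}(t)$, and let $\mu_t$ be the de Finetti measure of $(\gamma^{(k)}(t))_k$. It remains to prove that $\gamma^{(k)}(t)=|S_t\phi\ra\la S_t\phi|^{\otimes k}$.

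\medskip
\noindent\textbf{Step 2: The measures are carried by $\cB_{\sqrt K}$.} Let $a=P_L(1-\Delta)$. Since $V_N\geq0$, we have $0\leq\overline a\leq h_N$, and so $\|R_N^{1/2}\overline aR_N^{1/2}\|\leq1$. By Lemma \ref{lem:commute}, $R_N^{1/2}$ commutes with $\overline a$ up to $o(1)$ in norm. Consequently,
\[
\big\|R_N^{k/2}\,\overline a^{\,k}R_N^{k/2}\big\|=\big\|(R_N^{1/2}\overline aR_N^{1/2})^k\big\|+o(1)\leq1+o(1).
\]
We take the expectation in the vector $h_N^{k/2}\Psi_{N,t}$, whose norm is at most $K^{k/2}$. This gives $\la\Psi_{N,t},\overline a^{\,k}\Psi_{N,t}\ra\leq K^k+o(1)$. All but $O(N^{k-1})$ of the $N^k$ terms in the expansion of $\overline a^{\,k}$ involve $k$ distinct particles. Hence
\[
\int\|P_L\psi\|_{H^1}^{2k}\,d\mu_t=\Tr a^{\otimes k}\gamma^{(k)}(t)=\lim_N\,\la\Psi_{N,t},\overline a^{\,k}\Psi_{N,t}\ra\leq K^k ,
\]
and the claim follows from \eqref{support}.

\medskip
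\noindent\textbf{Step 3: The measures solve the Liouville equation.} Insert \eqref{commutator} into \eqref{Heisenberg}. By \eqref{commbound}, the terms with $j\leq k$ contribute $O(1/N)$. The remaining interaction terms add up to $\sum_{\ell\leq k}[W_\ell[V_N],J]$, and we split $V_N=D_L+(V_N-D_L)$. The second part is controlled by \eqref{contact}. Since $D_L$ is bounded, the first part satisfies, uniformly in $s$,
\begin{align*}
\la\Psi_{N,s},[W_\ell[D_L],J]\Psi_{N,s}\ra&=\frac{N-k}N\Tr\Big([D_L(x_\ell-x_{k+1}),J]\,\gamma^{(k+1)}_{N,s}\Big)\\
&\longrightarrow\int\big\la\psi^{\otimes k},\big[(P_L|\psi|^2)(x_\ell),J\big]\psi^{\otimes k}\big\ra\,d\mu_s .
\end{align*}
Letting $N\to\infty$ in \eqref{Heisenberg}, we obtain
\[
\int p_J\,d\mu_t-\int p_J\,d\mu_0=i\int_0^t\!\!\int\Big(\omega_Jp_J+\sum_{\ell=1}^k\big\la\psi^{\otimes k},\big[(P_L|\psi|^2)(x_\ell),J\big]\psi^{\otimes k}\big\ra\Big)d\mu_s\,ds+O(L^{-1/4}).
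\]
For $\psi\in\cB_{\sqrt K}$, the functions $P_L|\psi|^2$ converge to $|\psi|^2$ in $L^2$, with norms $\lesssim K$. Also $|\la\psi^{\otimes k},[g(x_\ell),J]\psi^{\otimes k}\ra|\lesssim\|g\|$ when $\|\psi\|\leq1$, because $e_m$ and $e_n$ are bounded. We may therefore let $L\to\infty$ by dominated convergence. In view of \eqref{DpX}, the result is \eqref{Liouville} for $p=p_J$.

\medskip
\noindent\textbf{Step 4: Conclusion.} We have $\int|\la\phi,\psi\ra|^2d\mu_0=\la\phi,\gamma^{(1)}(0)\phi\ra=1$, and $\mu_0$ is carried by the unit ball of $L^2$. Hence $\mu_0$ is carried by the circle $\{e^{i\vartheta}\phi:\vartheta\in\R\}$. By Proposition \ref{prop:Liouville} and the identity $S_t(e^{i\vartheta}\phi)=e^{i\vartheta}S_t\phi$,
\[
\gamma^{(k)}(t)=\int|S_t\psi\ra\la S_t\psi|^{\otimes k}\,d\mu_0=|S_t\phi\ra\la S_t\phi|^{\otimes k}.
\]
The limit is the same for all subsequences, which proves \eqref{conv}. \qed

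\end{document}
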